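\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\def\C{{\mathbb C}}
\def\oM{{\overline{\mathcal M}}}
\def\cL{{\mathcal L}}
\def\cS{{\mathcal S}}
\def\cF{{\mathcal F}}
\def\cP{{\mathcal P}}
\def\cE{{\mathcal E}}
\def\J{\mathrm{J}}
\def\d{{\partial}}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\epsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{From the $r$-ELSV formula to Witten's class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every genus, Witten's $r$-spin class is a finite sum of push-forwards of Chern classes of Hodge bundles of cyclic coverings. The sum runs over partitions of $2g-2+n$ and involves neither virtual classes nor stable graphs. We also show that Witten's $(r+1)$-spin class is the lowest degree term of an explicit shift of the class in the $r$-ELSV formula. This gives the relation between the $r$-ELSV formula and Witten's theory whose existence was left open by Shadrin, Spitz, and Zvonkine. As a consequence, the $(r+1)$-spin intersection numbers are explicit finite combinations of Hurwitz numbers with completed $(r+1)$-cycles.
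\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we compare two kinds of classes on the moduli spaces of $r$th roots. The first is the total Chern class that enters ELSV-type formulas. The second is the virtual class that enters Witten's conjecture on the Gelfand-Dikii hierarchies. Shadrin, Spitz, and Zvonkine~\cite{SSZ} pointed out that it was unclear whether the $r$-ELSV formula could be related to Witten's conjecture. Both statements are now theorems~\cite{DKPS,FSZ}, but their proofs do not compare the two classes. We give two exact formulas that produce the second class from the first.

\subsection{The spaces of $r$th roots}

Fix $r\geq1$ and $s\in\{0,1\}$. For $w_1,\dots,w_n\in\{1,\dots,r\}$, consider the compactified moduli space of genus~$g$ curves with marked points $x_1,\dots,x_n$ and a line bundle $\cL$ such that
$$
\cL^{\otimes r}\simeq K_{\log}^{\otimes s}\Bigl(-\sum w_ix_i\Bigr),
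\qquad K_{\log}=K\Bigl(\sum x_i\Bigr),
$$
see~\cite{Chiodo}. We always assume that $n\geq1$ and $\chi=2g-2+n>0$. The space is empty unless $\sum w_i=s\chi \bmod r$. In that case its map $\rho$ to $\oM_{g,n}$ has degree $r^{2g-1}$. Let $p$ be the projection of the universal curve.

\begin{notation}
We set
$$
\Omega^s_{g,n}(w_1,\dots,w_n)=\rho_*\,c(-R^\bullet p_*\cL)\in H^*(\oM_{g,n}),
$$
and regard $\Omega^s_{g,n}$ as a multilinear form on the vector space $V$ with basis $e_1,\dots,e_r$.
\end{notation}

For $s=1$ this is the push-forward of the class $\cS$ of~\cite{SSZ}, where the indices are $w_i-1$. For $s=0$ we have $R^0p_*\cL=0$, so we are dealing with the Chern class of a vector bundle. Its fiber is an eigenspace in $H^1(\mathcal O)$ of a cyclic covering of the curve. This Hurwitz-Hodge class appears in the ELSV formula of Johnson, Pandharipande, and Tseng~\cite{JPT}.

\subsection{Witten's class}

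Let $q\geq2$ and $a_1,\dots,a_n\in\{0,\dots,q-2\}$. Witten's class $W^q_{g,n}(a_1,\dots,a_n)\in H^*(\oM_{g,n})$, see~\cite{Witten,PV}, has complex degree
$$
D^q=\frac{(q-2)(g-1)+\sum a_i}{q}
$$
and is zero if this number is not an integer. We use the normalization of~\cite{PPZ1}, in which $W^q_{0,3}=\delta_{a_1+a_2+a_3,\,q-2}$ and $W^2_{g,n}=1$. In genus~$0$ Witten's class comes from the Euler class of a vector bundle. In higher genus the spin bundle may have sections, and a virtual construction is needed.

\subsection{Main theorem}

For a partition $\mu=(\mu_1,\dots,\mu_\ell)$ let $z_\mu=|\mathrm{Aut}\,\mu|\prod\mu_j$. Denote by $\pi$ any of the forgetful maps $\oM_{g,n+\ell}\to\oM_{g,n}$.

\begin{theorem}\label{Thm:Main}
Let $r\geq2$ and $a_1,\dots,a_n\in\{0,\dots,r-2\}$. For $k\geq0$ set
$$
Z_k=\sum_{\mu}\frac{r^{\ell}}{z_\mu}\,
\pi_*\Omega^0_{g,n+\ell}(a_1+1,\dots,a_n+1,\;r-\mu_1,\dots,r-\mu_\ell),
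$$
where $\mu$ runs over the partitions of $k$ with all parts smaller than~$r$. Then
$$
W^r_{g,n}(a_1,\dots,a_n)=(-1)^{n+D^r}\,r^{1-g}\,Z_{2g-2+n},
$$
and $Z_k=0$ for all $k>2g-2+n$.
\end{theorem}

If $D^r$ is not an integer, the equality means that both classes vanish. Note that $Z_k$ is built from total Chern classes, so it is part of the statement that all components of $Z_{2g-2+n}$ except one cancel.

For example, let $g=n=1$ and $a_1=0$. Chiodo's formula gives $\pi_*\Omega^0_{1,2}(1,r-1)=-(r-1)/r$, and we recover $W^r_{1,1}(0)=r-1$.

\subsection{The class $\cS$ and Witten's $(r+1)$-spin class}

Let $\cP$ be the affine space of monic polynomials $P(z)$ of degree~$r$ with $P(0)=0$. Fractional powers of $P$ are expanded at $z=\infty$, and $(\cdot)_+$ denotes the polynomial part. The forms
\begin{equation}\label{eq:phi}
\varphi_w=\frac1w\,d\bigl(P^{w/r}\bigr)_+,\qquad w=1,\dots,r,
\end{equation}
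are a basis of $\cF=\{f(z)\,dz\mid \deg f<r\}$. Define $t^s(P)=\sum t_we_w\in V$ by
\begin{equation}\label{eq:t}
t_w=\frac{r}{r-w}\,[z^{-s}]\,P^{1-w/r}\quad(w<r),\qquad t_r=s\,[z^{r-1}]\,P.
\end{equation}

Choose $c\in\C$ with $(-c)^r=-1$, and define $P_*\in\cP$ by
$$
zP_*'-r=r(z-c)^r.
$$
Put $t_*=t^1(P_*)$. For $0\leq a\leq r-1$ let $f_a\in V$ be the vector of coordinates of $(z-c)^a dz$ in the basis~\eqref{eq:phi} of $P_*$.

\begin{theorem}\label{Thm:S}
Let $r\geq1$, $a_1,\dots,a_n\in\{0,\dots,r-1\}$, and $D=D^{r+1}$. The sum
$$
\sum_{m\geq0}\frac1{m!}\,\pi_*\Omega^1_{g,n+m}(f_{a_1},\dots,f_{a_n},t_*,\dots,t_*)
$$
is finite and vanishes in degrees smaller than~$D$. If $D$ is an integer, its part of degree $D$ equals
$$
C\cdot W^{r+1}_{g,n}(a_1,\dots,a_n),\qquad
C=\Bigl(\frac rc\Bigr)^{g-1}\Bigl(-\frac{(r+1)c}{r}\Bigr)^{D}.
$$
\end{theorem}

For $r=1$ this says that $1-\lambda_1+\lambda_2-\cdots$ starts with $1$, which is the reason why the ELSV formula is related to the Witten-Kontsevich theorem. For $r=2$ we have $c^2=-1$, $t_*=4e_1-4ce_2$, $f_0=e_1$, $f_1=e_2+ce_1$, and the theorem produces the $3$-spin class from square roots.

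In Theorem~\ref{Thm:Hurwitz} we deduce a formula for all $(r+1)$-spin intersection numbers in terms of Hurwitz numbers with completed $(r+1)$-cycles. Its case $r=1$ is the inversion of the ELSV formula due to Kazarian and Lando~\cite{KL}.

\subsection{Earlier work}

Gu\'er\'e~\cite{Guere} expressed the product of Witten's class with $\lambda_g$ through characteristic classes of $R^\bullet p_*\cL$ and of the Hodge bundle. Pandharipande, Pixton, and Zvonkine~\cite{PPZ1,PPZ2} computed Witten's class itself as a sum over stable graphs, using Teleman's theorem~\cite{Teleman}. The corresponding spectral curves are described in~\cite{CCGG}. The spectral curves of the classes $\Omega^s$ were found in~\cite{SSZ,LPSZ}, and their deformations for $s=0$ are used in~\cite{BDKLM} to study double Hurwitz numbers.

Our method is to deform the spectral curve of~\cite{SSZ} until its critical points collide. The idea of reaching a spin theory as a limit of Givental graph sums is due to Janda~\cite{Janda}. Genlik and Janda~\cite{GJ} study limits of cohomological field theories in negative spin, and limits of the topological recursion are treated in~\cite{BBCKS}. What we add is two degenerations for which the limit is extracted from a polynomial, so that it gives an exact finite formula.

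\begin{remark}
Our identities hold after the push-forward to $\oM_{g,n}$, and we rely on~\cite{PPZ2} to recognize Witten's class. We do not give new proofs of the $r$-ELSV formula or of Witten's conjecture. Nor do we address the equality of virtual classes of stable maps suggested in~\cite{SSZ}.
\end{remark}

\subsection{Plan of the paper}

In Section~\ref{Sec:Graph} we recall the graph sum attached to a spectral curve. In Section~\ref{Sec:Classes} we write $\Omega^s$ and $W^q$ in this form and bound the degree of $\Omega^s$. Section~\ref{Sec:Proof} contains the proofs of Theorems~\ref{Thm:Main} and~\ref{Thm:S}, followed by the computations that they use. Section~\ref{Sec:Hurwitz} is devoted to Hurwitz numbers.

\subsection{Notation}

\begin{itemize}
\item Cohomology has complex coefficients, and degrees are complex degrees. The part of degree $d$ of a class $G$ is $G^{[d]}$.
\item The classes $\kappa_k$ are those of Arbarello and Cornalba, so that $\kappa_0=2g-2+n$.
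\item $\J=e^{2\pi i/r}$, and $B_k$ are the Bernoulli polynomials.
\item Limits of formal power series are taken coefficient by coefficient.
\end{itemize}

\section{The graph sum of a spectral curve}\label{Sec:Graph}

This section recalls Givental's $R$-matrix action~\cite{Givental} in the form that it takes for a spectral curve, cf.~\cite{DOSS}.

\subsection{Laplace series}

Let $\alpha$ be a simple critical point of a holomorphic function~$x$. Choose a local coordinate $u$ with $x=x(\alpha)+u^2/2$. For a holomorphic form $\varphi=\sum b_ku^k du$ put
$$
\la\varphi\ra(\zeta)=\sum_{k\geq0}(2k-1)!!\,b_{2k}\zeta^k
\ \sim\ \frac1{\sqrt{2\pi\zeta}}\int e^{-(x-x(\alpha))/\zeta}\varphi .
$$
The coefficients depend holomorphically on $x$ and $\varphi$. Let $Q$ be a holomorphic function and $\d$ the derivative with respect to a parameter. Integration by parts and differentiation under the integral give
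\begin{align}
\la Q\,dx\ra&=\zeta\la dQ\ra,\label{eq:L1}\\
\zeta\,\d\la\varphi\ra&=\zeta\la\d\varphi\ra-\la(\d x-\d x(\alpha))\,\varphi\ra,\label{eq:L2}\\
\zeta^2\frac{d}{d\zeta}\la\varphi\ra&=\la(x-x(\alpha))\,\varphi\ra-\frac\zeta2\la\varphi\ra.\label{eq:L3}
\end{align}
Indicating the function by a superscript, we also have
\begin{equation}\label{eq:L4}
\la\varphi\ra^{x}(\tau\zeta)=\tau^{-1/2}\la\varphi\ra^{x/\tau}(\zeta).
\end{equation}

\subsection{The graph sum}

Suppose that $dx$ has simple zeros $\alpha_1,\dots,\alpha_N$ and that $dy$ is holomorphic and nonzero at these points. Let $F$ be a space of forms that is mapped isomorphically onto $\C^N$ by evaluation at the points~$\alpha_j$. Write $\la\cdot\ra_j$ for the Laplace series at $\alpha_j$, and set
\begin{gather*}
A(\zeta)\varphi=\bigl(\la\varphi\ra_j(\zeta)\bigr)_{j=1}^N\quad(\varphi\in F),\\
U(\zeta)=A(\zeta)A(0)^{-1},\qquad \eta=A(0)^TA(0).
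\end{gather*}
Thus $\eta(\varphi,\varphi')=\sum_j\mathrm{Res}_{\alpha_j}\varphi\varphi'/dx$. We call the triple $(x,dy,F)$ {\em admissible} if $A(-\zeta)^TA(\zeta)=\eta$. In this case
\begin{equation}\label{eq:E}
E(\psi,\psi')=\frac{1-U(\psi)U(\psi')^T}{\psi+\psi'}
=\frac{1-A(\psi)\eta^{-1}A(\psi')^T}{\psi+\psi'}
\end{equation}
is a matrix of power series.

\begin{definition}
The class $G_{g,n}(\varphi^1,\dots,\varphi^n)\in H^*(\oM_{g,n})$ of an admissible triple is the sum over stable graphs $\Gamma$, with weights $1/|\mathrm{Aut}\,\Gamma|$, and over the colorings of their vertices by $1,\dots,N$, of the push-forwards from the boundary strata of the product of the following factors:
\begin{itemize}
\item $\la\varphi^i\ra_j(\psi_i)$ for the $i$th leg, attached to a vertex of color~$j$;
\item $E_{jj'}(\psi,\psi')$ for an edge joining vertices of colors $j$ and $j'$;
\item $\exp\bigl(-\sum_{k\geq0}y_{jk}\kappa_k\bigr)$ for a vertex of color $j$, where $\log\la dy\ra_j=\sum_{k\geq0} y_{jk}\zeta^k$.
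\end{itemize}
\end{definition}

The term $k=0$ at a vertex of genus $g'$ and valence $n'$ gives the factor $\la dy\ra_j(0)^{2-2g'-n'}$. Hence $G_{g,n}$ does not depend on the signs of the local coordinates.

\begin{remark}\label{Rem:scale}
Replacing $\zeta$ by $\tau\zeta$ in all Laplace series multiplies $G^{[d]}_{g,n}$ by~$\tau^d$. Indeed, $E(\psi,\psi')$ becomes $\tau E(\tau\psi,\tau\psi')$, and each edge accounts for one unit of codimension.
\end{remark}

\section{The classes $\Omega^s$ and $W^q$}\label{Sec:Classes}

\subsection{Chiodo's formula}

Set
$$
\gamma_w(\zeta)=\exp\sum_{k\geq1}(-1)^{k-1}\frac{B_{k+1}(w/r)}{k(k+1)}\zeta^k .
$$
We have $\gamma_0=\gamma_r$ and $\gamma_w(-\zeta)\gamma_{r-w}(\zeta)=1$.

\begin{theorem}[Chiodo~\cite{Chiodo}, in the form of {\cite[Corollary~4]{JPPZ}}]\label{Thm:Chiodo}
The class $\Omega^s_{g,n}(w_1,\dots,w_n)$ is a sum over stable graphs whose half-edges carry weights in $\{1,\dots,r\}$. The $i$th leg has weight $w_i$. Modulo~$r$, the weights add up to $0$ on each edge and to $s(2g'-2+n')$ at each vertex. A weighted graph has coefficient $r^{2g-1-h^1(\Gamma)}/|\mathrm{Aut}\,\Gamma|$, and its legs, edges, and vertices carry the factors
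$$
\gamma_{w_i}(\psi_i),\qquad
\frac{1-\gamma_w(\psi)\gamma_{w'}(\psi')}{\psi+\psi'},\qquad
\exp\Bigl(-\sum_{k\geq1}\kappa_k\,[\zeta^k]\log\gamma_s\Bigr).
$$
\end{theorem}

The next lemma is a version of the local computation of~\cite{SSZ,LPSZ}.

\begin{lemma}\label{Lem:origin}
The triple $x=z^r-r\log z$, $dy=z^{s-1}dz$, $F=\cF$ is admissible, and
$$
G_{g,n}(z^{w_1-1}dz,\dots,z^{w_n-1}dz)=\Omega^s_{g,n}(w_1,\dots,w_n).
$$
\end{lemma}

\begin{proof}
The critical points are $\J^j$. We have
$$
\int_0^\infty e^{-x/\zeta}z^{w-1}dz=\frac1r\,\zeta^{1/\zeta+w/r}\,\Gamma\Bigl(\frac1\zeta+\frac wr\Bigr).
$$
Stirling's expansion and the symmetry $z\mapsto\J z$ give
$$
\la z^{w-1}dz\ra_j=r^{-1}\J^{jw}\gamma_w(\zeta),\qquad 0\leq w\leq r.
$$
Hence $A(-\zeta)^TA(\zeta)$ is the constant matrix $r^{-1}\delta_{w+w'\bmod r}$, and
$$
E_{jj'}=\frac1r\sum_{w+w'=0\bmod r}\J^{jw+j'w'}\,
\frac{1-\gamma_w(\psi)\gamma_{w'}(\psi')}{\psi+\psi'}.
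$$
The sum over the color of a vertex imposes the congruence of Theorem~\ref{Thm:Chiodo} and gives a factor~$r$. The total exponent of $r$ is therefore $\chi-n-\#\text{edges}+\#\text{vertices}=2g-1-h^1(\Gamma)$.
\end{proof}

\subsection{Degree bounds}

The virtual rank of $-R^\bullet p_*\cL$ is
$$
e=g-1+\frac{\sum w_i-s\chi}{r}.
$$

\begin{lemma}\label{Lem:bound}
The class $c_j(-R^\bullet p_*\cL)$ vanishes for $j>e$ if $s=0$, and for $j>e+2g$ if $s=1$.
\end{lemma}

A vanishing of this kind for square roots appears in~\cite{BPV}.

\begin{proof}
Let $\sigma$ be a section of $\cL$ on a fiber. If $s=0$, then $\sigma^r$ is a regular function vanishing at $x_1$. Thus $\sigma=0$, and $R^1p_*\cL$ is a vector bundle of rank~$e$.

Let $s=1$. Represent $R^\bullet p_*\cL$ by a complex of vector bundles $F_0\to F_1$. Let $h=c_1(\mathcal O(1))$ on the bundle of lines in $F_0$. For $j>e$ the class $c_j(F_1-F_0)$ is the push-forward of
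$$
h^{j-e-1}\,c_{\rm top}(F_1\otimes\mathcal O(1)).
$$
The second factor is represented by a cycle on the locus of lines spanned by sections $\sigma$ of~$\cL$. On this locus $\sigma\mapsto\sigma^r$ embeds $\mathcal O(-r)$ as a subbundle of the Hodge bundle~$\mathbb E$, so $c_g(\mathbb E\otimes\mathcal O(r))=0$ there. Multiply by $c_g(\mathbb E^\vee\otimes\mathcal O(r))$ and use Mumford's relation $c(\mathbb E)c(\mathbb E^\vee)=1$. We get $h^{2g}=0$ on this locus, which proves the lemma.
\end{proof}

An additional marked point of weight $w$ increases $e$ by $(w-s)/r$, while forgetting it lowers the degree by~$1$. Thus the {\em shifted class}
\begin{equation}\label{eq:shift}
\Omega^{s,t}_{g,n}(\cdots)=\sum_{m\geq0}\frac1{m!}\,\pi_*\Omega^s_{g,n+m}(\cdots,t,\dots,t)
\end{equation}
is a polynomial in $t\in V$ for $s=1$. For $s=0$ it is a polynomial on the hyperplane $t_r=0$, which contains all the vectors $t^0(P)$.

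\subsection{Witten's class as a graph sum}

\begin{theorem}[Pandharipande, Pixton, Zvonkine~\cite{PPZ1,PPZ2}]\label{Thm:PPZ}
For $q\geq3$ the classes
$$
\widetilde W_{g,n}(a_1,\dots,a_n)=\sum_{m\geq0}\frac{q^m}{m!}\,\pi_*W^q_{g,n+m}(a_1,\dots,a_n,1,\dots,1)
$$
form a cohomological field theory. Its Frobenius algebra is $\C[v]/(v^{q-1}-1)$, with basis $v^a$, $0\leq a\leq q-2$, and metric $\delta_{a+b,q-2}$. It is obtained from its degree~$0$ part by the unit-preserving action of the unique matrix $R=1+R_1\zeta+\cdots$ such that
$$
[R_{m+1},\cE]=(m+\nu)R_m,\qquad m\geq0.
$$
Here $\cE$ is the multiplication by $(q-1)v$, and $\nu(v^a)=\bigl(\frac{a+1}q-\frac12\bigr)v^a$. In this action the legs carry $R^{-1}(\psi)$.
\end{theorem}

The part of degree $D^q$ of $\widetilde W_{g,n}$ is $W^q_{g,n}$, since the terms with $m>0$ have smaller degree.

\begin{lemma}\label{Lem:Witten}
For $q\geq2$ the triple
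$$
x=v^q-qv,\qquad dy=dv,\qquad F=\mathrm{span}(dv,v\,dv,\dots,v^{q-2}dv)
$$
is admissible. Denote its class $G_{g,n}(v^{a_1}dv,\dots,v^{a_n}dv)$ by $\widehat G_q$. If $D=D^q$ is an integer, then
$$
\widehat G_q^{[D]}=(-1)^Dq^{g-1}\,W^q_{g,n}(a_1,\dots,a_n).
$$
\end{lemma}

\begin{proof}
For $q=2$ we have $\la dv\ra=2^{-1/2}$ and $\widehat G_2=2^{g-1}$. Let $q\geq3$. The critical points are the roots of $v^{q-1}=1$, and $\eta(v^adv,v^bdv)=q^{-1}\delta_{a+b,q-2}$. So we obtain the Frobenius algebra of Theorem~\ref{Thm:PPZ}, with the metric divided by~$q$. Further, $x(\alpha_j)=-(q-1)\alpha_j$ and
$$
x\,v^adv=\frac{v^{a+1}}q\,dx-(q-1)v^{a+1}dv,\qquad v^{q-1}dv=dv+\frac{dx}q.
$$
By~\eqref{eq:L1} and~\eqref{eq:L3}, the matrix $X=A(0)^{-1}A(\zeta)$ satisfies
$$
\zeta^2\,\frac{dX}{d\zeta}=[\cE,X]+\zeta X\nu .
$$
Hence $X(-\zeta)^{-1}$ satisfies $[R,\cE]=\zeta^2\,dR/d\zeta+\zeta\nu R$, and so it is the matrix $R$ of Theorem~\ref{Thm:PPZ}. Admissibility is the symplectic condition for~$R$.

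Thus our graph sum is the $R$-matrix action written in the basis of normalized idempotents, with two changes. The sign of $\zeta$ gives the factor $(-1)^d$ in degree~$d$, and the rescaling of the metric gives the factor $q^{g-1}$.
\end{proof}

\section{Witten's class as a limit of Chiodo's classes}\label{Sec:Proof}

To $P\in\cP$ we assign the triple
\begin{equation}\label{eq:curve}
x=P(z)-r\log z,\qquad dy=z^{s-1}dz,\qquad F=\cF .
\end{equation}
Its critical points are the roots of $zP'-r$. Let $\cP^\circ\subset\cP$ be the connected open set where these roots are simple. Both theorems follow from the next statement, which is proved at the end of the section.

\begin{proposition}\label{Prop:shift}
For $P\in\cP^\circ$ the triple~\eqref{eq:curve} is admissible, and
$$
G_{g,n}(\varphi_{w_1},\dots,\varphi_{w_n})=\Omega^{s,t}_{g,n}(w_1,\dots,w_n),\qquad t=t^s(P).
$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
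Take $s=0$, $w_i=a_i+1$, $D=D^r$, and
$$
P=(z+\eps)^r-\eps^r .
$$
Then $\varphi_w=(z+\eps)^{w-1}dz$ and $t_{r-k}=r\eps^k/k$ for $1\leq k<r$. Proposition~\ref{Prop:shift} shows that, whenever $P\in\cP^\circ$, the class $G=G_{g,n}(\varphi_{w_1},\dots,\varphi_{w_n})$ is the value of a polynomial:
\begin{equation}\label{eq:poly}
G=\sum_{k\geq0} Z_k\,\eps^k .
\end{equation}
We compute its asymptotics as $\eps\to-\infty$. Put $\eps=-\delta^{1-r}$ and $\tau=\delta^r$, where $\delta\to0^+$.

In the coordinate $v=(z+\eps)/\delta$ we have
$$
\frac{dx}\tau=r\Bigl(v^{r-1}-\frac1{1+\tau v}\Bigr)dv,\qquad
dy=\frac{\tau\,dv}{1+\tau v},\qquad
\varphi_w=\delta^wv^{w-1}dv .
$$
So there are $r-1$ simple critical points $\alpha_1,\dots,\alpha_{r-1}$ that tend to those of $v^r-rv$. Denote the Laplace series of this last function by $\la\cdot\ra^\circ_j$. By~\eqref{eq:L4}, for $1\leq j\leq r-1$,
\begin{equation}\label{eq:near}
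\begin{aligned}
\la\varphi_w\ra_j(\tau\zeta)&=\delta^w\tau^{-1/2}\bigl(\la v^{w-1}dv\ra^\circ_j(\zeta)+o(1)\bigr),\\
\la dy\ra_j(\tau\zeta)&=\tau^{1/2}\bigl(\la dv\ra^\circ_j(\zeta)+o(1)\bigr).
\end{aligned}
\end{equation}

To see the remaining critical point $\alpha_0$ we use the coordinate $\sigma=\eps^{r-1}z$, in which
$$
dx\to r(\sigma-1)\frac{d\sigma}\sigma,\qquad dy=\frac{d\sigma}\sigma,\qquad
\eps^{r-w}\varphi_w\to d\sigma .
$$
The point $\alpha_0$ tends to $\sigma=1$. In particular, $P\in\cP^\circ$ for small $\delta$, and
\begin{equation}\label{eq:far}
\la\varphi_w\ra_0(\tau\zeta)=\eps^{w-r}\bigl(r^{-1/2}+o(1)\bigr),\qquad
\la dy\ra_0(\tau\zeta)=r^{-1/2}+o(1).
\end{equation}

Now replace $\zeta$ by $\tau\zeta$ in the graph sum, multiply the $i$th leg by $\delta^{-w_i}\tau^{1/2}$, and multiply each vertex by $\tau^{(2g'-2+n')/2}$. We claim that every factor has a limit.

The legs and vertices of colors $j\geq1$ tend to those of $\widehat G_r$, by~\eqref{eq:near}. The vertices of color~$0$ tend to zero, by~\eqref{eq:far} and stability. The legs of color~$0$ also tend to zero, because $(r-1)(r-w_i)\geq w_i$.

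For the edges we use the metric computed in Lemma~\ref{Lem:flat} below. The $(j,j')$ entry of $A\eta^{-1}A^T$ is
$$
r\sum_{w=1}^{r-1}\la\varphi_w\ra_j\la\varphi_{r-w}\ra_{j'}+r\la\varphi_r\ra_j\la\varphi_r\ra_{j'} .
$$
For $j,j'\geq1$ the last term is $O(\tau)$, and the sum tends to the corresponding entry for $\widehat G_r$. For $j=0$ and $j'\geq1$ the $w$th term of the sum is $O(\tau^{r-w-1/2})$, and the last term is $O(\tau^{1/2})$. For $j=j'=0$ the entry tends to~$1$. Hence all edge factors~\eqref{eq:E} converge.

In the limit only the graphs without vertices of color~$0$ survive, and their sum is~$\widehat G_r$. By Remark~\ref{Rem:scale} we have multiplied $G^{[d]}$ by $\tau^{d+(\chi+n)/2}\delta^{-\sum w_i}$. Since $\sum w_i=r(D-g+1)+\chi$, this means that
\begin{equation}\label{eq:limit}
\tau^{d-D}(-\eps)^{-\chi}\,G^{[d]}\longrightarrow\widehat G_r^{[d]} .
\end{equation}

Compare this with~\eqref{eq:poly}. If $d<D$, then $G^{[d]}=o(|\eps|^\chi)$, so $Z_k^{[d]}=0$ for all $k\geq\chi$. If $d=D$, then $Z_k^{[D]}=0$ for $k>\chi$, and Lemma~\ref{Lem:Witten} gives
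$$
Z_\chi^{[D]}=(-1)^{\chi+D}r^{g-1}W^r_{g,n}(a_1,\dots,a_n).
$$
Finally, by Lemma~\ref{Lem:bound} the class $Z_k$ has degree at most
$$
g-1+\frac{\sum w_i-k}r=D+\frac{\chi-k}r .
$$
Thus $Z_k^{[d]}=0$ for $d>D$ and $k\geq\chi$. Since $\chi=n\bmod2$, the theorem follows.
\end{proof}

\begin{remark}
For $d>D$ the last bound and~\eqref{eq:limit} give $\widehat G_r^{[d]}=0$. These are the tautological relations of~\cite{PPZ2}. Here they come from the rank of a Hodge bundle.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{Thm:S}]
The sum is finite by Lemma~\ref{Lem:bound}. Take $s=1$. For small $\delta>0$ let $c_\delta$ be the solution of $(-c_\delta)^r=\delta^r-1$ close to~$c$, and define $P_\delta\in\cP^\circ$ by
$$
zP_\delta'-r=r\bigl((z-c_\delta)^r-\delta^r\bigr).
$$
Let $G$ be the graph sum of $P_\delta$ evaluated on the forms $(z-c_\delta)^{a_i}dz$. The basis~\eqref{eq:phi} and the class $\Omega^{1,t^1(P)}_{g,n}$ depend polynomially on~$P$. By Proposition~\ref{Prop:shift}, the class $G$ therefore tends to the sum in the theorem as $\delta\to0$.

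Put $z=c_\delta+\delta v$ and $\tau=\beta\delta^{r+1}$, where $\beta=r/((r+1)c)$. Then
\begin{gather*}
\frac{dx}\tau\to(r+1)(v^r-1)\,dv,\qquad dy=\delta\,dv,\\
(z-c_\delta)^adz=\delta^{a+1}v^adv .
\end{gather*}
All $r$ critical points tend to those of $v^{r+1}-(r+1)v$, and $\cF$ is the space of forms of Lemma~\ref{Lem:Witten} for $q=r+1$. Hence $U(\tau\zeta)$ tends to the matrix $U$ of that lemma. By~\eqref{eq:L4}, the $i$th leg acquires the factor $\delta^{a_i+1}\tau^{-1/2}$, and the vertices together acquire $(\delta\tau^{-1/2})^{-\chi}$. Thus
$$
\tau^dG^{[d]}=\tau^{g-1}\delta^{\sum a_i+2-2g}\bigl(\widehat G^{[d]}_{r+1}+o(1)\bigr).
$$
Since $\sum a_i+2-2g=(r+1)(D-g+1)$, we obtain
$$
G^{[d]}=\beta^{g-1-d}\,\delta^{(r+1)(D-d)}\bigl(\widehat G^{[d]}_{r+1}+o(1)\bigr).
$$
The limit is zero for $d<D$. For $d=D$ it equals $\beta^{g-1-D}(-1)^D(r+1)^{g-1}W^{r+1}_{g,n}=C\,W^{r+1}_{g,n}$, by Lemma~\ref{Lem:Witten}.
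\end{proof}

It remains to prove Proposition~\ref{Prop:shift}. Below, $\d$ is a constant vector field on $\cP$, acting at fixed~$z$. Note that $\d P\,dy\in\cF$.

\subsection{The flat basis}

Division by $zP'-r$ defines an operator $M$ on $\cF$ and polynomials $Q_w\in z\C[z]$ such that
\begin{equation}\label{eq:M}
\d P\cdot\varphi_w=M\varphi_w+Q_w\,dx .
\end{equation}

\begin{lemma}\label{Lem:flat}
We have
$$
\eta(\varphi_w,\varphi_{w'})=\frac1r\,\delta_{w+w'\bmod r},\qquad
\d\varphi_w=dQ_w,\qquad
\d P\,dy=\sum_w\d t_w\,\varphi_w .
$$
\end{lemma}

\begin{proof}
At infinity $\varphi_w=\frac1w\,dP^{w/r}+O(z^{-2})\,dz$ and $dx=dP-r\,dz/z$. Therefore
\begin{equation}\label{eq:infty}
\frac{r\varphi_w}{dx}=P^{w/r-1}+\delta_{w,r}\,z^{-r}+O(z^{-r-1}).
\end{equation}
For $\varphi\in\cF$ the form $\varphi_w\varphi/dx$ has no pole at $0$, so $\eta(\varphi_w,\varphi)$ is its coefficient of $z^{-1}dz$ at infinity. The error term in~\eqref{eq:infty} does not contribute to this coefficient. For $\varphi=\varphi_{w'}$ the first term contributes $1/r$ exactly when $w+w'=r$, and the second one exactly when $w=w'=r$. This proves the first equality.

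The ratio $M\varphi_w/dx$ is bounded at infinity, and $\deg\d P<r$. By~\eqref{eq:M} and~\eqref{eq:infty},
$$
Q_w=\frac1rP^{w/r-1}\d P+O(1)=\frac1w\,\d P^{w/r}+O(1),
$$
which gives the second equality.

For $w<r$ the coefficient of $\varphi_w$ in $\d P\,dy$ is
$$
r\,\eta(\varphi_{r-w},\d P\,dy)=[z^{-s}]\,P^{-w/r}\d P=\d t_w .
$$
The coefficient of $\varphi_r$ is that of $z^{r-1}dz$, which is $\d t_r$.
\end{proof}

We write $A$, $M$, and $\eta$ as matrices in the basis $\varphi_w$. Let $\Lambda$ be the diagonal matrix with entries $\Lambda_j=\d P(\alpha_j)$, and let $Y_j=\la dy\ra_j$. Equations~\eqref{eq:L1}, \eqref{eq:L2} and Lemma~\ref{Lem:flat} give
\begin{equation}\label{eq:ODE}
\zeta\,\d A=\Lambda A-AM,\qquad
\la\d P\,dy\ra_j=\Lambda_jY_j-\zeta\,\d Y_j .
\end{equation}
In particular, $\Lambda A(0)=A(0)M$, and so $M^T\eta=\eta M$.

\begin{lemma}\label{Lem:adm}
The triple~\eqref{eq:curve} is admissible for every $P\in\cP^\circ$.
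\end{lemma}

\begin{proof}
By~\eqref{eq:ODE}, the matrix $H=A(-\zeta)^TA(\zeta)$ satisfies $\zeta\,\d H=M^TH-HM$. The constant matrix $\eta$ satisfies the same equations, and $H=\eta$ at $P=z^r$ by Lemma~\ref{Lem:origin}. By induction on the order, all derivatives of $H-\eta$ vanish at this point. The coefficients of $H$ are holomorphic on the connected set $\cP^\circ$, so $H=\eta$.
\end{proof}

\subsection{Variation of the graph sum}

The following identity is a standard feature of Givental's formalism. We include a direct proof.

\begin{lemma}\label{Lem:var}
On $\cP^\circ$ we have
$$
\d\,G_{g,n}(\varphi_{w_1},\dots,\varphi_{w_n})
=\pi_*G_{g,n+1}(\varphi_{w_1},\dots,\varphi_{w_n},\d P\,dy).
$$
\end{lemma}

\begin{proof}
A stable graph with $n+1$ legs is obtained from one with $n$ legs in one of two ways. Either the last leg is attached to an old vertex, or it is attached to a new trivalent vertex of genus~$0$ placed on a leg or on an edge. By~\eqref{eq:ODE}, a new vertex of color $j$ together with the last leg contributes $\Lambda_j$.

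Suppose that the last leg is attached to an old vertex of color~$j$. Since $\kappa_k=\pi^*\kappa_k+\psi_{n+1}^k$ for $k\geq0$, the factor of this vertex is the pull-back of the old factor divided by $Y_j(\psi_{n+1})$. By~\eqref{eq:ODE}, the last leg then effectively carries
$$
\Lambda_j-\psi_{n+1}\,\d\log Y_j(\psi_{n+1}).
$$
The second term pushes forward to $-\sum_k\d y_{jk}\,\kappa_k$, which gives the derivative of the vertex factor. To the first term we apply the string equation. It gives one summand for each half-edge at the vertex, in which the series $f(\psi)$ on this half-edge is replaced by $\Lambda_j(f(\psi)-f(0))/\psi$.

We group these summands with the new vertices. On a leg we obtain
$$
\Lambda\frac{A(\psi)-A(0)}\psi+\frac{1-U(\psi)}\psi\,\Lambda A(0)
=\frac{\Lambda A(\psi)-A(\psi)M}\psi=\d A(\psi).
$$
For an edge write $U_1=U(\psi)$ and $U_2=U(\psi')^T$. We obtain
\begin{multline*}
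\Lambda\frac{E-E(0,\psi')}\psi+\frac{E-E(\psi,0)}{\psi'}\Lambda+E(\psi,0)\,\Lambda\,E(0,\psi')\\
=\frac{U_1\Lambda U_2}{\psi\psi'}-\frac{\Lambda U_1U_2}{\psi(\psi+\psi')}-\frac{U_1U_2\Lambda}{\psi'(\psi+\psi')} .
\end{multline*}
On the other hand, $U_1U_2=A(\psi)\eta^{-1}A(\psi')^T$ with $\eta$ constant, so~\eqref{eq:ODE} gives
$$
\d(U_1U_2)=\frac{\Lambda U_1U_2-U_1\Lambda U_2}\psi+\frac{U_1U_2\Lambda-U_1\Lambda U_2}{\psi'} .
$$
Thus the contribution of the edge is $-\d(U_1U_2)/(\psi+\psi')=\d E$. The lemma follows from the Leibniz rule.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:shift}]
Admissibility is Lemma~\ref{Lem:adm}. Identify $e_w$ with $\varphi_w$. By Lemmas~\ref{Lem:flat} and~\ref{Lem:var}, the left-hand sides satisfy the system
$$
\d\,\Phi_{g,n}(\cdots)=\pi_*\Phi_{g,n+1}(\cdots,\d t).
$$
The right-hand sides satisfy it by~\eqref{eq:shift}. At $P=z^r$ we have $t=0$, and the two sides agree for all $n$ by Lemma~\ref{Lem:origin}. By induction on the order, all their derivatives agree at this point. Both sides are holomorphic on the connected set $\cP^\circ$, so they are equal.
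\end{proof}

\section{Witten's correlators as completed Hurwitz numbers}\label{Sec:Hurwitz}

\subsection{Inversion of the $r$-ELSV formula}

Define a multilinear bracket on $V[\psi]$ by
$$
\la e_{w_1}\psi^{d_1},\dots,e_{w_n}\psi^{d_n}\ra^{\cS}_g
=\int_{\oM_{g,n}}\Omega^1_{g,n}(w_1,\dots,w_n)\,\psi_1^{d_1}\cdots\psi_n^{d_n}.
$$
It vanishes unless $\sum w_i=\chi\bmod r$, which we now assume. Let $k_i=rp_i+r-w_i$ be positive integers and $b=(\sum k_i+\chi)/r$. Denote by $h_{g,r;k_1,\dots,k_n}$ the Hurwitz number with $b$ completed $(r+1)$-cycles and profile $(k_1,\dots,k_n)$, normalized as in~\cite{SSZ}. The $r$-ELSV formula, proved in~\cite{DKPS}, reads
$$
h_{g,r;k_1,\dots,k_n}=b!\,r^{b+\chi}\prod_{i=1}^n\frac{(k_i/r)^{p_i}}{p_i!}
\int_{\oM_{g,n}}\frac{\Omega^1_{g,n}(w_1,\dots,w_n)}{\prod(1-k_i\psi_i/r)} .
$$
The integral is a polynomial in the variables $k_i/r$ of degree less than $L=3g-2+n$. Lagrange interpolation gives
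\begin{multline}\label{eq:inverse}
\la e_{w_1}\psi^{d_1},\dots,e_{w_n}\psi^{d_n}\ra^{\cS}_g
=\sum_{p_1,\dots,p_n=1}^{L}\frac{h_{g,r;k_1,\dots,k_n}}{b!\,r^{b+\chi}}\\
\times\prod_{i=1}^n\Biggl(\frac{p_i!}{(k_i/r)^{p_i}}\,
[u^{d_i}]\prod_{\substack{1\leq j\leq L\\ j\neq p_i}}\frac{u-j-1+w_i/r}{p_i-j}\Biggr).
\end{multline}

\subsection{The formula}

Define a map $I$, linear over Laurent polynomials in $\psi$, by
$$
I(z^{rj+w-1}dz)=\prod_{i=0}^{j-1}\Bigl(1+\bigl(i+\tfrac wr\bigr)\psi\Bigr)\,e_w,
\qquad j\geq0,\quad 1\leq w\leq r.
$$
Put
$$
\theta_{d,a}=\Bigl(\psi^d\,I\bigl(e^{(z^r-P_*)/\psi}(z-c)^adz\bigr)\Bigr)_+\in V[\psi],
$$
where we keep the nonnegative powers of $\psi$. Only finitely many terms of the exponential contribute, because $\deg(z^r-P_*)<r$.

\begin{theorem}\label{Thm:Hurwitz}
In the notation of Theorem~\ref{Thm:S}, suppose that $\sum d_i+D=3g-3+n$. Then
\begin{multline*}
\int_{\oM_{g,n}}W^{r+1}_{g,n}(a_1,\dots,a_n)\,\psi_1^{d_1}\cdots\psi_n^{d_n}\\
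=\frac1C\sum_{m\geq0}\frac1{m!}\,
\la\theta_{d_1,a_1},\dots,\theta_{d_n,a_n},\underbrace{t_*,\dots,t_*}_m\ra^{\cS}_g .
\end{multline*}
The sum is finite. By~\eqref{eq:inverse} it is an explicit linear combination of genus~$g$ Hurwitz numbers with completed $(r+1)$-cycles.
\end{theorem}

\begin{proof}
Finiteness follows from Lemma~\ref{Lem:bound}. We use the comparison of descendants and ancestors due to Kontsevich and Manin~\cite{KM}, see also~\cite{Givental}. Let $\bullet$ be the quantum product of $\Omega^{1,t}$. Let $S=1+S_1\psi^{-1}+\cdots$ be the solution of $\psi\,\d S=\d t\bullet S$ with $S=1$ at $t=0$. Then, for all $\theta_i\in V[\psi]$,
\begin{multline*}
\sum_{m\geq0}\frac1{m!}\la\theta_1,\dots,\theta_n,t,\dots,t\ra^{\cS}_g\\
=\int_{\oM_{g,n}}\Omega^{1,t}_{g,n}\bigl((S\theta_1)_+(\psi_1),\dots,(S\theta_n)_+(\psi_n)\bigr).
\end{multline*}

We compute $S$ at $t=t^1(P)$. By Proposition~\ref{Prop:shift} for $(g,n)=(0,3)$, the operator $\d t\,\bullet$ is~$M$. Define
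$$
Te_w=I\bigl(e^{(z^r-P)/\psi}\varphi_w\bigr)
$$
as a power series in the coefficients of $P-z^r$. By its definition, $I$ annihilates $\psi\,dQ-Q\,d(z^r-r\log z)$ for every $Q\in z\C[z]$. Apply this term by term to $Q=e^{(z^r-P)/\psi}Q_w$. Together with~\eqref{eq:M} and Lemma~\ref{Lem:flat}, it gives $\psi\,\d T=-TM$. Since $T=1$ at $P=z^r$, we have $T=S^{-1}$.

Thus $\theta_{d,a}=(\psi^dS^{-1}f_a)_+$ at $P=P_*$. As $S$ contains no positive powers of $\psi$, it follows that $(S\theta_{d,a})_+=\psi^df_a$. The sum in the theorem is therefore
$$
\int_{\oM_{g,n}}\Omega^{1,t_*}_{g,n}(f_{a_1},\dots,f_{a_n})\,\psi_1^{d_1}\cdots\psi_n^{d_n}.
$$
Only the part of degree $D$ contributes to this integral, and Theorem~\ref{Thm:S} identifies it with $C\,W^{r+1}_{g,n}$.
\end{proof}

\end{document}
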